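\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\def\bA{{\mathbb A}}
\def\bF{{\mathbb F}}
\def\bG{{\mathbb G}_{\mathrm m}}
\def\bP{{\mathbb P}}
\def\bZ{{\mathbb Z}}
\def\cY{{\mathcal Y}}
\def\rK{{\mathrm K}}
\def\rN{{\mathrm N}}
\def\CH{\mathrm{CH}}

\title[Quartic hypersurfaces]{Stable irrationality of quartic hypersurfaces via Weil reciprocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of B\"ohning, von Bothmer, Pirutka and Zhang that very general quartic hypersurfaces have no integral decomposition of the diagonal. The argument rests on Weil reciprocity and an explicit equation. It covers all positive dimensions and all characteristics.
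\end{abstract}

\maketitle

\section{Introduction}

A variety is \emph{rational} when its function field is purely transcendental over the ground field, and \emph{stably rational} when its product with some projective space is rational. Deciding which smooth hypersurfaces have these properties is an old problem. The first irrational Fano examples were the quartic and cubic threefolds \cite{IM,CG}, and Koll\'ar \cite{Kol} found many more in higher dimensions.

Much of what is known about stable rationality comes from specializing a decomposition of the diagonal, a technique due to Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. Totaro \cite{Tot} used it for very general complex hypersurfaces whose degree is at least about two thirds of the dimension. Schreieder \cite{Sch19a,Sch19b} extended it to badly singular degenerations and reached a logarithmic bound. Hotchkiss \cite{Hot} obtained the first bound independent of the dimension, namely degree at least five.

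For quartics, dimensions three to six were treated one at a time, in \cite{CTP}, \cite{Tot,Sch19b}, \cite{NO,PS} and \cite{Ott} respectively. B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} then handled all dimensions from seven on, which completed the problem in characteristic different from $2$. Liang--Xu \cite{LX} added characteristic $2$.

The purpose of this note is to give a short proof of the resulting statement, independent of the cases known before.

\begin{theo}[cf.\ Theorem~\ref{thm:generic} and Corollary~\ref{coro:main}]\label{thm:main}
Let $k$ be an uncountable algebraically closed field of any characteristic, and let $d\geq4$ and $n\geq2$. A very general hypersurface of degree $d$ in $\bP^n_k$ has no integral decomposition of the diagonal. Consequently it is not stably rational.
\end{theo}

The case $d=4$, $\mathrm{char}(k)\ne2$ is \cite[Theorem 1.1]{BBPZ}. Apart from standard facts on valuations and on the diagonal, the proof quotes two results: Weil reciprocity in Milnor $K$-theory, and the existence of the specialization map on Chow groups. It does not use unramified cohomology, alterations, Schreieder's specialization and vanishing theorems, or a proper model of the degeneration.

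\subsection*{Overview of the proof}

In Section~\ref{sect:ref} we study the affine variety $Y$ given by
\[
 T_0=T_0^2+\sum_{j=1}^r a_jT_j^2+t\sum_{i=1}^m\frac{(z_i-1)^2}{z_i},
 \qquad z_1\cdots z_m\ne0,
\]
where the $a_j$ are monomials in the $z_i$, and $1,a_1,\ldots,a_r,z_1,\ldots,z_m$ are distinct modulo squares. At a place at infinity of a curve in $Y$, the leading terms on the right must cancel. This cancellation kills the contribution of that place to the reciprocity law for the symbol $\{z_1,\ldots,z_m\}$. Evaluating the symbol therefore respects rational equivalence on $Y$, and it distinguishes two explicit points.

In Section~\ref{sect:quart} we degenerate an open subset of a quartic to $Y$. The coordinates of the quartic include the $z_i$, together with variables which specialize to the inverses $z_i^{-1}$ and to the consecutive products $z_iz_{i+1}$. The degeneration is checked by one substitution.

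Several ideas are taken from earlier work. The most important one is from \cite[Section 4]{BBPZ}: if the directions normal to a toric variety are rescaled with unequal weights, then a product of two quadrics containing it can tend to a monomial times a square. Subforms of Pfister forms, and the parameter $t$ that keeps the symbol nonzero, are used as in \cite{Sch19b}, which builds on \cite{CTO,HPT}. Anisotropy is used to exclude cancellation in \cite{Hot,BBPZ}, and the base already has dimension linear in $n$ in \cite{Hot}. Evaluation on zero-cycles is a form of Merkurjev's pairing \cite{Mer}. Specialization in nonproper families appears in \cite{LS,LZ}, and symbols and valuation criteria are applied to affine reference varieties in \cite[Section 3.1]{LX}.

The contribution here is the choice of equations. The equation of $Y$ makes the analysis at infinity a few lines long. The chain of products $z_iz_{i+1}$ takes the place of the Segre varieties of \cite{BBPZ} and their combinatorics, and it also works in low dimensions.

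\medskip

\textbf{AI disclosure.} The construction, the proofs and the text of this note were produced by the AI model Claude.

\section{Generalities}\label{sect:gen}

Let $F$ be a field in which $-1$ is a square; characteristic $2$ is allowed. We write $\rK_*(F)=K^M_*(F)/2$ for Milnor $K$-theory modulo $2$. This graded ring is generated by the elements $\{a\}$, $a\in F^\times$, subject to $\{ab\}=\{a\}+\{b\}$, $\{a,1-a\}=0$ and $2=0$. It is commutative, and $\{a,a\}=\{a,-1\}=0$.

A discrete valuation $v\colon F^\times\twoheadrightarrow\bZ$ with residue field $\kappa(v)$ has a residue map $\partial_v\colon\rK_{m+1}(F)\to\rK_m(\kappa(v))$, which satisfies
\begin{equation}\label{eqn:res}
 \partial_v\{a,u_1,\ldots,u_m\}=v(a)\{\bar u_1,\ldots,\bar u_m\}
 \qquad\text{for units }u_1,\ldots,u_m.
\end{equation}
A finite extension $L'/L$ has a norm map $\rN_{L'/L}\colon\rK_m(L')\to\rK_m(L)$. Norms are transitive, and restriction to $L'$ followed by $\rN_{L'/L}$ is multiplication by $[L':L]$. If $F$ is the function field of an integral curve over $L$, then \emph{Weil reciprocity} states that
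\begin{equation}\label{eqn:weil}
 \sum_v\rN_{\kappa(v)/L}(\partial_v\beta)=0
 \qquad\text{for all }\beta\in\rK_{m+1}(F),
\end{equation}
where $v$ runs over the discrete valuations of $F$ trivial on $L$. For these facts see \cite[Chapter 7]{GS} and \cite[Section 1 and Proposition 2.2]{Ros}.

For $I\subset\{1,\ldots,m\}$ put $z_I=\prod_{i\in I}z_i$. The first lemma is a classical property of Pfister forms \cite{EL}; see also \cite{Sch21}.

\begin{lemm}\label{lemm:pfister}
Let $z_1,\ldots,z_m\in F^\times$ be such that $\alpha=\{z_1,\ldots,z_m\}\ne0$. Let $q=\sum_Iz_Ix_I^2$, where the $x_I\in F$ are not all zero. Then $q\ne0$ and $\alpha\cdot\{q\}=0$.
\end{lemm}

\begin{proof}
We use induction on $m$. For $m=0$, $q$ is a nonzero square. For $m\geq1$, put $\beta=\{z_1,\ldots,z_{m-1}\}\neq0$ and write $q=q_0+z_mq_1$, where $q_0,q_1$ are sums of the same shape in $z_1,\ldots,z_{m-1}$. If all the $x_I$ in one of these sums vanish, apply the induction hypothesis to the other and use $\alpha\cdot\{z_m\}=0$.

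Otherwise $q_0q_1\ne0$ and $\beta\cdot\{q_0\}=\beta\cdot\{q_1\}=0$. Then $\alpha=\beta\cdot\{y\}$ with $y=-z_mq_1/q_0$, so $y\ne1$. Hence $q=q_0(1-y)\ne0$, and $\alpha\cdot\{q\}=\alpha\cdot\{q_0\}+\beta\cdot\{y,1-y\}=0$.
\end{proof}

\begin{lemm}\label{lemm:min}
Let $v$ be a discrete valuation on $F$, and let $\varphi,z_1,\ldots,z_m\in F^\times$ satisfy $\partial_v\{\varphi,z_1,\ldots,z_m\}\ne0$. Then for all $x_I\in F$,
\[
 v\Bigl(\sum_Iz_Ix_I^2\Bigr)=\min_I\,v(z_Ix_I^2).
\]
\end{lemm}

\begin{proof}
Choose a uniformizer $\pi$ and an indeterminate $s$. Taking leading terms gives a homomorphism
\[
 \lambda\colon F^\times\to\kappa(v)(s)^\times,\qquad
 \lambda(u\pi^e)=\bar us^e\quad(u\text{ a unit}).
\]
The residue of $\{a_0,\ldots,a_m\}$ at $v$ equals the residue of $\{\lambda a_0,\ldots,\lambda a_m\}$ at $s=0$. Indeed, by multilinearity we may assume that each $a_i$ is a unit or $\pi$. If $\pi$ occurs at least twice then both symbols vanish, and otherwise \eqref{eqn:res} applies. It follows that $\{\lambda z_1,\ldots,\lambda z_m\}\ne0$.

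We may assume that $e=\min_Iv(z_Ix_I^2)$ is finite. By Lemma~\ref{lemm:pfister}, the sum of $\lambda(z_I)\lambda(x_I)^2$ over the $I$ attaining this minimum is nonzero. That sum is $s^e$ times the residue class of $\pi^{-e}\sum_Iz_Ix_I^2$, so the latter element is a unit.
\end{proof}

Let $X$ be a smooth projective geometrically integral variety. An \emph{integral decomposition of the diagonal} is an equality $\Delta_X=[X\times z]+\Gamma$ in the Chow group of $X\times X$, where $z$ is a zero-cycle of degree one and the support of $\Gamma$ does not dominate the first factor. One exists if $X$ is stably rational. If one exists, then $\deg\colon\CH_0(X_E)\to\bZ$ is an isomorphism for every extension $E$ of the ground field. See \cite[Proposition 1.4 and Lemme 1.5]{CTP}.

We need only the following basic form of the specialization method; compare \cite[Section 3]{LS}.

\begin{lemm}\label{lemm:spec}
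Let $\ell$ be an algebraically closed field, and let $X$ be a smooth projective geometrically integral variety over $\ell(\tau)$. Let $\cY$ be an affine $\ell[\tau]$-scheme of finite type whose generic fiber is an open subscheme of $X$, and let $Y$ be its fiber at $\tau=0$. Suppose that there are a field $L\supset\ell$ and points $P_0,P_1\in Y(L)$ such that
\begin{enumerate}
\item $\cY$ is smooth over $\ell[\tau]$ at $P_0$ and $P_1$;
\item $[P_0]\ne[P_1]$ in $\CH_0(Y_L)$.
\end{enumerate}
Then $X$ has no integral decomposition of the diagonal over $\overline{\ell(\tau)}$.
\end{lemm}

\begin{proof}
Suppose that there is a decomposition. It is defined over a finite extension of $\ell(\tau)$, hence over the completion of that extension at a place above $\tau=0$. As $\ell$ is algebraically closed, this completion is $\ell(\!(\pi)\!)$, with $\tau\in\pi\ell[[\pi]]$.

Put $R=L[[\pi]]$ and $E=L(\!(\pi)\!)$. By (1) and Hensel's lemma, $P_0$ and $P_1$ lift to sections of $\cY_R$. Their generic points are $E$-points of $X$, so they have the same class in $\CH_0(X_E)$. By restriction to an open subset, they have the same class in $\CH_0(\cY_E)$. There is a specialization homomorphism $\CH_0(\cY_E)\to\CH_0(Y_L)$, which sends a closed point to the special fiber of its closure; it does not require properness \cite[Section 20.3]{Ful}. Applying it gives $[P_0]=[P_1]$, contrary to (2).
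\end{proof}

\section{An affine quadric fibration with a nontrivial zero-cycle}\label{sect:ref}

In this section $\ell$ is an algebraically closed field, and $t\in\ell$ is transcendental over the prime field $\bF$. We construct the special fiber $Y$ and the two points required by Lemma~\ref{lemm:spec}.

\subsection{Construction}

Let $m\geq1$ and $r\geq0$, and put
\[
 \gamma(z)=\frac{(z-1)^2}{z}=z-2+z^{-1}.
\]
Let $c_0,\ldots,c_r$ be monomials in $z_1,\ldots,z_m$ such that the exponent vectors of
\begin{equation}\label{eqn:classes}
 c_0,\ c_1,\ \ldots,\ c_r,\quad c_0z_1,\ \ldots,\ c_0z_m
\end{equation}
are pairwise distinct modulo $2$. We then call
\begin{equation}\label{eqn:Psi}
 \Psi=c_0\Bigl(T_0^2-T_0+t\sum_{i=1}^m\gamma(z_i)\Bigr)+\sum_{j=1}^rc_jT_j^2
\end{equation}
a \emph{reference polynomial}. It lies in $A=\ell[z_1^{\pm1},\ldots,z_m^{\pm1},T_0,\ldots,T_r]$ and defines
\[
 Y=\{\Psi=0\}\subset\bG^m\times\bA^{r+1}.
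\]

\begin{prop}\label{prop:pairing}
Let $L\supset\ell$ be a field. The assignment
\[
 P\longmapsto\rN_{\kappa(P)/L}\{z_1(P),\ldots,z_m(P)\}
\]
on closed points of $Y_L$ induces a homomorphism $\Phi\colon\CH_0(Y_L)\to\rK_m(L)$.
\end{prop}

\begin{proof}
Extend the assignment linearly to a map $\Phi$ on zero-cycles. Let $C\subset Y_L$ be an integral closed curve with function field $F$, and let $\varphi\in F^\times$. We must show that $\Phi(\operatorname{div}\varphi)=0$. Put $\beta=\{\varphi,z_1,\ldots,z_m\}\in\rK_{m+1}(F)$.

Let $v$ be a discrete valuation of $F$, trivial on $L$, with $\partial_v\beta\ne0$. We claim that $v$ is centered at a point of the affine curve $C$. In $F$ we have
\[
 T_0=T_0^2+\sum_{j=1}^r\frac{c_j}{c_0}T_j^2+\sum_{i=1}^mt\,\frac{(z_i-1)^2}{z_i}.
\]
Since $t$ is a square in $\ell$, each summand on the right has the form $z_Ix_I^2$. The sets $I$ that occur are distinct, by the condition on \eqref{eqn:classes}. Lemma~\ref{lemm:min} therefore shows that every summand has valuation at least $v(T_0)$.

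For the first summand this reads $2v(T_0)\geq v(T_0)$, so $v(T_0)\in[0,\infty]$. Thus all summands have nonnegative valuation. If $v(z_i)\ne0$, then $v(t\gamma(z_i))=-|v(z_i)|<0$. Hence all $z_i$ are units. So are the $c_j/c_0$, and therefore $v(T_j)\geq0$ for all $j$. The coordinate ring of $C$ is thus contained in the valuation ring of $v$, as claimed.

For $v$ centered on $C$, denote its center by $P_v$. By \cite[Example 1.2.3]{Ful},
\[
 \operatorname{div}\varphi=\sum_{v\text{ centered on }C}v(\varphi)\,[\kappa(v):\kappa(P_v)]\,P_v .
\]
Formula \eqref{eqn:res} and the properties of the norm give
\[
 \Phi(\operatorname{div}\varphi)=\sum_{v\text{ centered on }C}\rN_{\kappa(v)/L}(\partial_v\beta).
\]
By the claim, the remaining valuations have $\partial_v\beta=0$. So the sum vanishes by \eqref{eqn:weil}.
\end{proof}

\subsection{Two inequivalent points}

\begin{prop}\label{prop:points}
There are a field $L\supset\ell$ and points $P_0,P_1\in Y(L)$ such that $\partial\Psi/\partial T_0$ is nonzero at both, and $[P_0]\ne[P_1]$ in $\CH_0(Y_L)$.
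\end{prop}

\begin{proof}
Extend the $t$-adic valuation of $\bF(t)$ to a valuation $w$ of $\ell$, with value group $\Lambda$. Extend it further to a rational function field $\ell(\zeta_1,\ldots,\zeta_m)$ by
\[
 w\Bigl(\sum_\nu a_\nu\zeta^\nu\Bigr)=\min_{a_\nu\neq0}\,(w(a_\nu),\nu)\in\Lambda\times\bZ^m,
\]
using the lexicographic order. Let $L$ be the henselization, which has the same value group. (See \cite[Chapters 2, 3 and 5]{EP} for these constructions.)

Each $t\gamma(\zeta_i)$ has positive valuation, because the $\Lambda$-component of its valuation is $w(t)>0$. Hence $T^2-T+t\sum_i\gamma(\zeta_i)$ reduces to $T(T-1)$, and so it has a root $\theta\in L$ with $w(\theta)>0$. Put
\[
 P_0=(1,\ldots,1;\,0,0,\ldots,0),\qquad
 P_1=(\zeta_1,\ldots,\zeta_m;\,\theta,0,\ldots,0).
\]
Both points lie on $Y$, and $\partial\Psi/\partial T_0=c_0(2T_0-1)$ is nonzero at both.

We have $\Phi(P_0)=0$ and $\Phi(P_1)=\{\zeta_1,\ldots,\zeta_m\}$, so it remains to show that this symbol is nonzero. Let $w'\colon L^\times\to\bZ^m$ be the second component of $w$, and consider the multilinear map
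\[
 (a_1,\ldots,a_m)\longmapsto\det\bigl(w'(a_1),\ldots,w'(a_m)\bigr)\bmod2 .
\]
If $a_i+a_j=1$ with $i\neq j$, then either $w(a_i)=w(a_j)$ or one of the two is zero, and the determinant vanishes. We obtain a homomorphism $\rK_m(L)\to\bZ/2$, which sends $\{\zeta_1,\ldots,\zeta_m\}$ to $1$.
\end{proof}

\section{Quartic degeneration}\label{sect:quart}

\subsection{Strategy}

We look for a quartic in $n$ affine variables that tends to a reference polynomial after a change of coordinates depending on $\tau$. The factor $c_0$ in \eqref{eqn:Psi} will clear the denominators of three of the terms $\gamma(z_i)$. For each of the others we introduce a variable $y_i$ that tends to $z_i^{-1}$.

The rescaled difference $y_i-z_i^{-1}$ must become one of the variables $T_j$. The obvious quartic $(z_iy_i-1)^2$ gives it a square coefficient, and \eqref{eqn:classes} allows this only once. We therefore add variables $p_i$ tending to $z_iz_{i+1}$, which supply further quadratic relations for $y_i$. They also supply further relations for one another. Indeed, with $\eta_i=p_i-z_iz_{i+1}$, the polynomial
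\[
 z_{i-1}\eta_i-z_{i+1}\eta_{i-1}=z_{i-1}p_i-z_{i+1}p_{i-1}
\]
is a quadric. If $\eta_{i-1}$ tends to zero faster than $\eta_i$, the product of this quadric with $\eta_i$ has leading term $z_{i-1}\eta_i^2$. These coefficients are distinct modulo squares, so no more auxiliary variables are needed.

\subsection{The equation}\label{sect:eq}

For $n=2,3,4$, let $f_\tau$ be the reference polynomial \eqref{eqn:Psi} with the following data.
\[
\begin{array}{c|c|c|l}
 n&m&r&\text{coefficients}\\\hline
 2&1&0&c_0=z_1\\
 3&2&0&c_0=z_1z_2\\
 4&2&1&c_0=z_1z_2,\ c_1=1
\end{array}
\]
In each case the condition on \eqref{eqn:classes} holds, and $f_\tau$ is a polynomial of degree at most four that does not involve $\tau$.

For $n\geq5$, write $n=3b-1+e$ with $b\geq2$ and $e\in\{0,1,2\}$. Name the $n$ coordinates of $\bA^n$
\[
 x,\quad z_1,\ldots,z_b,\quad p_1,\ldots,p_{b-1},\quad y_3,\ldots,y_b,\quad T_0,\ldots,T_e;
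\]
there is no $y_i$ when $b=2$. We use the conventions
\[
 z_0=z_{b+1}=1,\qquad p_0=z_1,\qquad p_b=z_b,\qquad T_j=0\ \text{ for }j>e.
\]
Define polynomials of degree four by
\begin{align*}
 D_i&=(p_i-z_iz_{i+1})(z_{i-1}p_i-z_{i+1}p_{i-1})\qquad(1\leq i\leq b-1),\\
 E_i&=(p_{i-1}y_i-z_{i-1})(p_iy_i-z_{i+1})\qquad(3\leq i\leq b),\\
 G&=xp_1\Bigl(T_0^2-T_0+t\sum_{i=3}^b(z_i-2+y_i)\Bigr)\\
  &\qquad+t\,xz_1z_2\bigl(\gamma(x)+\gamma(z_1)+\gamma(z_2)\bigr)+xT_1^2+z_bT_2^2,
\end{align*}
and put
\begin{equation}\label{eqn:f}
 f_\tau=\sum_{i=1}^{b-1}\tau^{-2(b+1-i)}D_i+\tau^{-2}\sum_{i=3}^bE_i+G.
\end{equation}
Thus for every $n\geq2$ we have a polynomial $f_\tau$ in $n$ variables, of degree at most four, with coefficients in $\bZ[t,\tau^{-1}]$.

\begin{exam}
For quartic sixfolds, $n=7$ and $b=e=2$, so
\begin{align*}
 f_\tau={}&\tau^{-4}(p_1-z_1z_2)^2+xp_1(T_0^2-T_0)+xT_1^2+z_2T_2^2\\
 &+t\bigl(z_1z_2(x-1)^2+xz_2(z_1-1)^2+xz_1(z_2-1)^2\bigr).
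\end{align*}
\end{exam}

\subsection{Change of coordinates}

Let $\ell$ and $t$ be as in Section~\ref{sect:ref}, and let $\tau$ be an indeterminate. Recall that $A$ is the coordinate ring of $\bG^m\times\bA^{r+1}$ over $\ell$.

\begin{prop}\label{prop:degen}
For every $n\geq2$ there are a reference polynomial $\Psi\in A$, with $m+r+1=n$, and an open immersion
\[
 \iota\colon\bG^m\times\bA^{r+1}\hookrightarrow\bA^n
\]
over $\ell(\tau)$, such that the components of $\iota$ lie in $A[\tau]$ and
\[
 \iota^*f_\tau\in\Psi+\tau A[\tau].
\]
\end{prop}

\begin{proof}
For $n\leq4$, take $\Psi=f_\tau$ and the standard inclusion. Let $n\geq5$. As coordinates on the torus take $x,z_1,\ldots,z_b$, so that $m=b+1$. As coordinates on $\bA^{r+1}$ take $T_0,\ldots,T_e$, $U_1,\ldots,U_{b-1}$ and $V_3,\ldots,V_b$. Define $\iota$ by
\[
 p_i=z_iz_{i+1}+\tau^{b+1-i}U_i,\qquad y_i=z_i^{-1}+\tau V_i,
\]
leaving the other coordinates unchanged. Over $\ell(\tau)$ we can solve for $U_i$ and $V_i$, so $\iota$ is an isomorphism onto $\{xz_1\cdots z_b\ne0\}$.

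With $U_0=U_b=0$, the formula for $p_i$ also holds for $i=0$ and $i=b$. In particular, $p_i\equiv z_iz_{i+1}\pmod{\tau^2}$ for all $0\leq i\leq b$. In $A[\tau]$, the factors of $D_i$ and $E_i$ become
\begin{align*}
 p_i-z_iz_{i+1}&=\tau^{b+1-i}U_i,\\
 z_{i-1}p_i-z_{i+1}p_{i-1}&=\tau^{b+1-i}(z_{i-1}U_i-\tau z_{i+1}U_{i-1}),\\
 p_{i-1}y_i-z_{i-1}&\equiv\tau z_{i-1}z_iV_i\pmod{\tau^2},\\
 p_iy_i-z_{i+1}&\equiv\tau z_iz_{i+1}V_i\pmod{\tau^2}.
\end{align*}
By \eqref{eqn:f}, $\iota^*f_\tau$ therefore lies in $A[\tau]$, and its value at $\tau=0$ is
\begin{align*}
 \Psi={}&xz_1z_2\Bigl(T_0^2-T_0+t\gamma(x)+t\sum_{i=1}^b\gamma(z_i)\Bigr)+xT_1^2+z_bT_2^2\\
 &+\sum_{i=1}^{b-1}z_{i-1}U_i^2+\sum_{i=3}^bz_{i-1}z_i^2z_{i+1}V_i^2 .
\end{align*}
This has the shape \eqref{eqn:Psi}, with $c_0=xz_1z_2$. The squarefree parts of the monomials \eqref{eqn:classes} are as follows.
\[
\begin{array}{l|l}
 \text{monomial}&\text{squarefree part}\\\hline
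 \text{coefficient of }U_1&1\\
 \text{coefficient of }U_i,\ 2\leq i\leq b-1&z_1,\ldots,z_{b-2}\\
 \text{coefficient of }V_b\text{ (if }b\geq3)&z_{b-1}\\
 \text{coefficients of }T_1,T_2\text{ (if present)}&x,\ z_b\\
 \text{coefficient of }V_i,\ 3\leq i\leq b-1&z_{i-1}z_{i+1}\\
 c_0x,\ c_0z_1,\ c_0z_2&z_1z_2,\ xz_2,\ xz_1\\
 c_0&xz_1z_2\\
 c_0z_i,\ 3\leq i\leq b&xz_1z_2z_i
\end{array}
\]
They are pairwise distinct, so $\Psi$ is a reference polynomial.
\end{proof}

\subsection{Degeneration of very general hypersurfaces}

\begin{theo}\label{thm:generic}
Let $k$ be an uncountable algebraically closed field with prime field $\bF$, and let $d\geq4$ and $n\geq2$. Let $X\subset\bP^n_k$ be defined by a form of degree $d$ whose $\binom{n+d}{d}$ coefficients are algebraically independent over $\bF$. Then $X$ is smooth and has no integral decomposition of the diagonal.
\end{theo}

\begin{proof}
The forms defining singular hypersurfaces make up a proper closed subset defined over $\bF$. Hence $X$ is smooth, and it is integral because $n\geq2$. Let $f$ be its equation on the standard chart $\bA^n$. Since $k$ has infinite transcendence degree over $\bF$, we can choose $t,\tau\in k$ algebraically independent over the field generated by the coefficients of $f$. With $f_\tau$ as in Section~\ref{sect:eq}, define a polynomial $J$ of degree at most $d$ by
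\[
 f=f_\tau+\tau J.
\]
The coefficients of $J$ and those of $f$ generate the same field over $\bF(t,\tau)$. So $t$, $\tau$ and the coefficients of $J$ are algebraically independent over $\bF$. Complete them to a transcendence basis $B$ of $k$, and let $\ell$ be the algebraic closure of $\bF(B\setminus\{\tau\})$ in $k$. Then $\ell$ contains $t$ and the coefficients of $J$, the element $\tau$ is transcendental over $\ell$, and $k=\overline{\ell(\tau)}$. In particular $X$ is defined over $\ell(\tau)$.

Take $\iota$ and $\Psi$ from Proposition~\ref{prop:degen}. As $\iota^*J\in A[\tau]$, we have $\iota^*f\in\Psi+\tau A[\tau]$. Put
\[
 \cY=\operatorname{Spec}A[\tau]/(\iota^*f).
\]
The map $\iota$ identifies the generic fiber of $\cY$ with an open subscheme of $X$, and the fiber at $\tau=0$ is $Y=\{\Psi=0\}$. Proposition~\ref{prop:points} gives points $P_0,P_1\in Y(L)$ with different classes in $\CH_0(Y_L)$. Since $\partial\Psi/\partial T_0$ is nonzero at these points, $\cY$ is smooth over $\ell[\tau]$ there. Lemma~\ref{lemm:spec} now applies.
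\end{proof}

\begin{coro}\label{coro:main}
For $k$, $d$ and $n$ as above, a very general hypersurface of degree $d$ in $\bP^n_k$ has no integral decomposition of the diagonal and is not stably rational.
\end{coro}

\begin{proof}
From the projective space of forms of degree $d$, remove the countably many proper closed subsets defined over $\bF$. At any remaining point, normalize one coefficient to be $1$. The other coefficients are then algebraically independent over $\bF$. After multiplying the form by an element of $k$ transcendental over the field they generate, all of its coefficients are algebraically independent. Theorem~\ref{thm:generic} gives the first assertion. The second follows, because a smooth projective stably rational variety has an integral decomposition of the diagonal.
\end{proof}

\end{document}
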